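\documentclass[10pt,a4paper]{amsart}
\usepackage{amssymb}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\ddc}{\mathrm{dd}^c}
\newcommand{\supp}{\operatorname{supp}}
\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\begin{document}

\title[Fuchsian foliated projective structures]{Fuchsian foliated projective structures and quotients of the ball}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study foliations by curves on projective manifolds for which the Poincar\'e uniformization of the leaves varies holomorphically. We prove, in every dimension, that if such a foliation is of general type and has only non-degenerate singularities, it is birational to the complex geodesic foliation of a finite-volume quotient of the complex ball. The same holds for arbitrary singularities when general type is defined through pluricanonical forms that are bounded for the Poincar\'e metric. No transverse smoothness of this metric is assumed. As an application, we classify the foliations with non-degenerate singularities and holomorphic Poincar\'e uniformization on projective threefolds.
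\end{abstract}

\maketitle

\section{Introduction}

Let \(\F\) be a singular holomorphic foliation by curves on a complex manifold \(M\) of dimension \(n=d+1\geq2\). A \emph{foliated projective structure} on \(\F\) is an atlas of flow boxes for its regular part, with values in \(\CC^d\times\PP^1\), whose changes of coordinates have the form
\[(t,z)\mapsto(f(t),g(t)z),\]
with \(g\) a holomorphic map to \(\mathrm{PSL}(2,\CC)\) \cite{DG23}. A hyperbolic leaf has a preferred projective structure, given by its universal covering by the disk. We say that \(\F\) is \emph{Fuchsian} if all of its leaves are hyperbolic and these preferred structures form a foliated projective structure.

In general, the Poincar\'e uniformization depends on the leaf in a much weaker way. Under suitable hypotheses, the Poincar\'e metric varies continuously \cite{LN94} and plurisubharmonically \cite{Bru10}. Ilyashenko's problem of simultaneous uniformization asks for holomorphic dependence, but allows arbitrary simply connected domains in place of round disks, and even this can fail \cite{Ily24,Glu02}.

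Deroin and Guillot \cite{DG25} studied \emph{strongly uniformizable} foliated projective structures, those whose developing map is injective on the universal covering of each leaf. They proved that, in even dimension, a foliation of general type with non-degenerate, non-dicritical singularities carries none. (General type means that the canonical bundle \(K_\F\) is big.) They also described two families of examples, the Hilbert modular foliations and the \emph{complex geodesic foliations}. The latter live on the projectivized tangent bundles of quotients of the ball \(\BB^{m+1}\), and their leaves are the lifts of the complex geodesics. They have odd dimension, and those of compact quotients are of general type. In both families the structure on the hyperbolic leaves is the Poincar\'e one.

The aim of this article is to show that the complex geodesic foliations are the only Fuchsian foliations of general type.

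\begin{thm}\label{thm:main}
Let \(\F\) be a Fuchsian foliation of general type, with only non-degenerate singularities, on a projective manifold \(M\) of dimension \(n\geq2\). Then \(n=2m+1\), and there are a lattice \(\Gamma\subset\mathrm{PU}(m+1,1)\) and a birational map
\[\Gamma\backslash\PP(T\BB^{m+1})\dashrightarrow M\]
taking the complex geodesic foliation and its projective structure to those of \(M\).
\end{thm}

The lattice may have torsion. In particular \(M\) is uniruled, although the hypotheses mention neither rational curves nor a group.

We will deduce Theorem~\ref{thm:main} from a birational statement, in which the singularities are arbitrary. Consider a foliated projective structure that is allowed to have poles. We call it \emph{circular} if there is a non-empty Zariski open set \(M^\circ\), on which the foliation and the structure are regular, with the following property. Every germ of projective parametrization of a leaf at a point of \(M^\circ\) extends to a holomorphic map from a round disk to \(M\), and this map cannot be continued across any point of the boundary circle. We call these maps \emph{maximal parametrizations}. In classical terms, we have an algebraic differential equation whose solutions have circles as movable natural boundaries, as happens for Halphen's equations \cite{Gui07}. A \emph{bounded form} of weight \(k\geq1\) is a rational section of \(K_\F^k\) whose pull-backs by the maximal parametrizations have uniformly bounded Poincar\'e norm.

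\begin{thm}\label{thm:circular}
Let \(\F\) be a foliation by curves on a projective manifold \(M\) of dimension \(n\geq2\), endowed with a circular foliated projective structure. If the quotients of bounded forms of equal weight generate the field \(\CC(M)\), the conclusion of Theorem~\ref{thm:main} holds.
\end{thm}

In low dimensions we need no hypothesis on \(K_\F\).

\begin{thm}\label{thm:three}
Let \(\F\) be a Fuchsian foliation with only non-degenerate singularities on a projective manifold \(M\) of dimension two or three. Then either
\begin{itemize}
\item \(\F\) is birational to the complex geodesic foliation of a finite-volume quotient of \(\BB^2\); or
\item \(\F\) is regular, and the universal covering of \(M\) is a product \(\HH\times Z\) in which the leaves are the half-planes \(\HH\times\{p\}\).
\end{itemize}
\end{thm}

We do not know whether Theorem~\ref{thm:main} has an analogue for all strongly uniformizable structures. The mere existence of a foliated projective structure is not enough (Section~\ref{sec:char}).

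The main difficulty in Theorem~\ref{thm:circular} is that, a priori, the disks vary only continuously and plurisubharmonically. We first show that the Monge--Amp\`ere measure of the Poincar\'e metric is invariant under the leafwise action of \(\mathrm{PSL}(2,\RR)\) (Section~\ref{sec:measure}). After rescaling along a bounded geodesic, this invariance becomes an equation that can be solved explicitly. Its solution shows that the disks over an unstable manifold form a Siegel domain (Section~\ref{sec:normal}). This gives smoothness and local homogeneity on an open set (Section~\ref{sec:local}), from which we recover the lattice (Section~\ref{sec:global}).

Several ideas come from other rigidity problems. The rescaling of currents along orbits was used to characterize Latt\`es and Kummer examples \cite{BD05,CD20}. The vanishing of invariant tensors by recurrence is a standard tool for Anosov flows \cite{Kan88,BFL92}. Appendix~\ref{app} contains a variant of Journ\'e's regularity lemma \cite{Jou88}.

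\section{Disks, tubes and foliations}\label{sec:tubes}

We write \(\ddc=\ii\partial\bar\partial\) and \(G=\mathrm{PSL}(2,\RR)\), and abbreviate ``plurisubharmonic'' to ``psh''. We use the Bedford--Taylor theory of bounded psh functions, as presented in \cite{GZ17}.

\subsection{Disks} A round disk in \(\PP^1\) is the set \(\{h>0\}\) for a unique Hermitian form \(h\) of determinant \(-1\). In an affine coordinate, \(h\) is a real combination of \(1\), \(\Re z\), \(\Im z\) and \(|z|^2\), and the Poincar\'e metric is \(2|dz|/h(z)\). For the upper half-plane \(\HH\), \(h=2\Im z\).

Let \(D_t=\{h_t>0\}\) be a continuous family of round disks over a complex manifold \(T\). We call \(U=\{(t,z)\mid z\in D_t\}\) a \emph{tube} if it is locally pseudoconvex. A \emph{morphism} of tubes is a holomorphic map \((t,z)\mapsto(f(t),g(t)z)\) sending fibers onto fibers. A \emph{frame} of \(U\) is a pair \((t,\gamma)\), with \(\gamma\) a M\"obius map from \(\HH\) onto \(D_t\). Set
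\[\phi(t,z)=-\log h_t(z),\qquad\Omega=\ddc\phi.\]
Morphisms preserve \(\phi\) up to pluriharmonic functions, and thus preserve \(\Omega\).

Over every holomorphic curve in \(T\), psh functions satisfy the local maximum principle on the complement of \(U\) \cite{Slo81}. We will use the following consequence.

\begin{itemize}
\item[(M)] Let \(Q\subset\CC\) be compact and \(\chi\) pluriharmonic near \(T\times Q\). If, for each \(t\), the maximum of \(\chi(t,\cdot)\) on \(Q\setminus D_t\) exists and is attained only in the interior of \(Q\), then this maximum is a psh function of \(t\).
\end{itemize}

For instance, in the coordinate \(w=1/(\zeta-z)\) the complement of \(D_t\) is a disk of radius \(e^{\phi(t,z)}\). Applying (M) to \(\pm\Re(\lambda w)\), with parameters \((t,z,\lambda)\), and adding the results, we see that \(|\lambda|e^\phi\) is psh. Hence \emph{\(\phi\) is psh}.

Suppose for a moment that \(h\) is smooth. Its Chern connection induces a \(G\)-connection on \(U\to T\) whose horizontal spaces are complex. Given \(t_0\), an isomorphism of tubes makes \(D_{t_0}=\HH\) and \(d_th=0\) at \(t_0\). In this gauge we see that horizontal and vertical vectors are \(\Omega\)-orthogonal. Thus \(\Omega=\omega+c\), where \(\omega\) is the vertical part and \(c=c(z)\) is a Hermitian form on \(T_{t_0}T\), equal to \(-\ddc_th/h\). Since \(\det h\) is constant, \(\ddc_th\) has no term in \(\Im z\), so that
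\begin{equation}\label{eq:c}
c(z)=\frac{c_++c_0\,\Re z+c_-|z|^2}{\Im z}.
\end{equation}
The forms \(c_+\), \(c_0\) and \(c_-\) are the components of the curvature of the connection.

\begin{lemma}\label{lem:poly}
Let \(U\) be a tube over a manifold of dimension \(d\). Locally on \(T\),
\[\Omega^{d+1}=p_t(z)\,dA_t(z)\,d\kappa(t),\]
where \(\kappa\) is a positive measure, \(dA_t\) is the Poincar\'e area form, \(p_t\geq0\), and \(h_t^dp_t\) is a polynomial of degree at most \(d\) in each of \(z\) and \(\bar z\).
\end{lemma}

\begin{proof}
The statement amounts to the fact that the measure \(h^{d+2}\Omega^{d+1}\) is annihilated by \(\partial_z^{d+1}\) and \(\partial_{\bar z}^{d+1}\). For any smooth family of disks, pseudoconvex or not, this follows from (\ref{eq:c}) and \(\Omega^{d+1}=(d+1)\,\omega\wedge c^d\).

In general, \(h_t\) is locally a smooth function of the four continuous psh functions \(u_l(t)=\phi(t,z_l)\), where the points \(z_l\) do not lie on a circle. Mollifying the \(u_l\) and normalizing the determinant gives smooth families \(h^{(j)}\). A smooth function of \((u_1,\dots,u_4,z)\) is locally a difference of two convex functions that increase with each \(u_l\). Hence \(\phi^{(j)}\) is locally the difference of two uniformly convergent sequences of psh functions. The powers of \(\Omega^{(j)}\) therefore have locally bounded mass and converge weakly to those of \(\Omega\), and the statement passes to the limit.
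\end{proof}

\subsection{Foliations}\label{sec:fol} Assume the hypotheses of Theorem~\ref{thm:circular}. Choose bounded forms \(s=(s_0,\dots,s_r)\) of the same weight \(k\) defining a birational map \([s]\) onto a subvariety of \(\PP^r\). Shrink \(M^\circ\) so that its complement is a divisor, \(s\) has neither zeros nor poles on it, and \([s]\) identifies it with a Zariski open subset of this subvariety.

Consider a projective flow box in \(M^\circ\), with transversal \(T=\{z=0\}\). Let \(\Pi_t:D_t\to M\) be the maximal parametrization extending the plaque of \(t\), and write \(\Pi(t,z)=\Pi_t(z)\) and \(\Pi_t^*s=S(t,z)\,dz^k\). Then
\begin{equation}\label{eq:bounded}|S(t,z)|\lesssim h_t(z)^{-k},\end{equation}
with a constant that does not depend on the flow box.

\begin{lemma}\label{lem:tube}
The disks \(D_t\) form a tube \(U\), the map \(S\) is holomorphic on \(U\), and \(\Pi\) is a local biholomorphism on \(\Pi^{-1}(M^\circ)\).
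\end{lemma}

\begin{proof}
Let \(t_j\to t\), and suppose that the complements of the \(D_{t_j}\) converge to \(K\), a closed round disk or a point. By (\ref{eq:bounded}), \(S(t,\cdot)\), and with it \(\Pi_t\), extends to \(\PP^1\setminus K\). By maximality, \(\PP^1\setminus K\subset D_t\).

The set \(\Pi_t^{-1}(M^\circ)\) has discrete complement in \(D_t\). Join one of its points to \(0\) by a simple arc within it. A chain of flow boxes continues \(\Pi\), as a local biholomorphism, to the product of a neighborhood of \(t\) with a connected neighborhood \(V\) of the arc. By maximality, \(V\subset D_{t'}\) for \(t'\) close to \(t\). Hence \(K\cap D_t\) is discrete, \(K=\PP^1\setminus D_t\), and the family is continuous.

The map \(S\) is locally bounded, holomorphic in \(z\), and holomorphic near \(z=0\), so it is holomorphic. It cannot be continued across any boundary point of \(U\), which is therefore locally pseudoconvex.
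\end{proof}

Let \(Y\) be the set of maximal parametrizations with domain \(\HH\). We identify \(y\in Y\) with \(y^*s/dz^k\in\mathcal O(\HH)^{r+1}\), and give \(Y\) the topology of locally uniform convergence. The group \(G\) acts on \(Y\) on the right, by precomposition. The maps \(z\mapsto e^{-R}z\) give the \emph{geodesic flow}.

A frame \((t,\gamma)\) of one of the above tubes defines the point \(\Pi_t\circ\gamma\) of \(Y\). This map from frames to \(Y\) is a local homeomorphism, because nearby parametrizations can be read in a flow box around any point at which \(\Pi_t\) meets \(M^\circ\). In particular, \(Y\) is locally compact. If two frames define the same point of \(Y\), the change of flow box extends to a germ of isomorphism of tubes, which preserves \(S\,dz^k\) and takes one frame to the other. We call it a \emph{holonomy}.

\subsection{Non-degenerate singularities} The next result reduces Theorem~\ref{thm:main} to Theorem~\ref{thm:circular}. Estimates of this kind are known (compare with \cite{DNS14}).

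\begin{prop}\label{prop:nondeg}
Let \(\F\) be a Fuchsian foliation with only non-degenerate singularities on a projective manifold. Its structure is circular, the holomorphic maps from the unit disk \(\DD\) to its leaves are equicontinuous, and every holomorphic section of \(K_\F^k\) vanishing at the singular points is a bounded form.
\end{prop}

\begin{proof}
Let \(M^\circ\) be the regular set. If the universal covering of a leaf extended across an arc, some radius would be mapped to a path converging inside the leaf, which is impossible. Thus the structure is circular.

If equicontinuity failed, Brody's lemma would give a non-constant map \(f:\CC\to M\) that is a limit of maps \(f_j\) into leaves. Suppose that \(f(\zeta)\) is a singular point, and let \(v\) generate \(\F\) near it. Write \(f_j'=a_jv(f_j)\). The holomorphic functions \(a_j\) are bounded on a small circle around \(\zeta\), hence inside it. So \(f'=av(f)\) with \(a\) holomorphic, and \(f\) is constant, a contradiction. Hence \(f\) lies in a leaf, which contradicts hyperbolicity.

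Now take a chart \(\{|x|<1\}\) around a singular point, with \(|v(x)|\asymp|x|\). Let \(f\) be the universal covering of a leaf, with \(f(0)=x\) small. By equicontinuity, \(f\) maps a fixed disk \(2\rho\DD\) into the chart. After a unitary change of coordinates, its components satisfy \(|f_l(0)|=|x|/\sqrt n\). If \(f'=av(f)\), then \(|a|\lesssim\sum|f_l'/f_l|\). The Riesz representation of the negative subharmonic functions \(\log|f_l|\) gives
\[|a(0)|\lesssim\int_{\rho\DD}|a|\lesssim\sum_l\int_{\rho\DD}\bigl|\nabla\log|f_l|\bigr|\lesssim\bigl|\log|x|\bigr|.\]
Up to a constant, the Poincar\'e norm of a section \(s\) at \(x\) is \(|s(v)|\,|a(0)|^k\). It is bounded if \(s(v)=O(|x|)\).
\end{proof}

If \(K_\F\) is big, take sections of one of its powers defining a birational map, and multiply them by a non-zero pluricanonical form vanishing at the singular points. This gives the hypothesis of Theorem~\ref{thm:circular}.

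\section{Examples}\label{sec:examples}

\subsection{The complex geodesic foliation}\label{sec:model} Let \(\BB=\BB^{m+1}\), with \(m\geq1\), and let \(\mathcal L\) be the manifold of the lines of \(\PP^{m+1}\) that meet \(\BB\). It has dimension \(2m\), and
\[\X=\PP(T\BB)=\{(p,\ell)\in\BB\times\mathcal L\mid p\in\ell\}\]
is, locally over \(\mathcal L\), a tube. We call it the \emph{model tube}. The group \(\mathrm{PU}(m+1,1)\) acts transitively on it, by isomorphisms of tubes. The quotient by a torsion-free cocompact lattice carries a regular Fuchsian foliation with ample canonical bundle \cite[Section~3.2]{DG25}. Such lattices exist for every \(m\), so the hypotheses of Theorem~\ref{thm:main} are satisfied in every odd dimension \(n\geq3\).

The Cayley transform sending \(\xi\in\partial\BB\) to infinity identifies the part of the model tube lying over the lines through \(\xi\) with the \emph{Siegel tube}
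\[\mathbb S=\{(x,z)\in\CC^m\times\CC\mid\Im z>|x|^2\}.\]
At \(x=0\), this tube has \(c(z)=|dx|^2/\Im z\).

\subsection{Characteristic foliations}\label{sec:char} Let \(M\) be a smooth ample divisor in a projective holomorphic symplectic manifold of dimension at least four. The Hamiltonian vector fields of its local equations define a regular foliation with \(K_\F=\mathcal O(M)|_M=K_M\), which is ample. The local foliated projective structures form a torsor under \(K_\F^2\), and \(H^1(M,K_M^2)=0\) by Kodaira's vanishing theorem. So \(\F\) has a foliated projective structure. Since \(M\) is not uniruled, \(\F\) is not birational to a complex geodesic foliation, and by Theorem~\ref{thm:main} it is not Fuchsian.

\section{The invariant measure}\label{sec:measure}

From here to the end of Section~\ref{sec:global} we keep the setting of Section~\ref{sec:fol}.

\subsection{Invariance} The Poincar\'e metrics of the disks define a continuous psh weight \(\phi\) on \(K_\F|_{M^\circ}\), with curvature \(\Omega\). The set \(\{y\in Y\mid y(\ii)\in M^\circ\}\) is a circle bundle over \(M^\circ\). Let \(\mu\) be the rotation-invariant lift of \(\Omega^n\) to it, seen as a measure on \(Y\).

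\begin{prop}\label{prop:inv}
The measure \(\mu\) is finite, non-zero and \(G\)-invariant. On each tube, for some measure \(\kappa\) on the base,
\begin{equation}\label{eq:MA}\Omega^n=dA_t(z)\,d\kappa(t).\end{equation}
\end{prop}

\begin{proof}
Let \(E=M\setminus M^\circ\). The foliation and the projective structure are meromorphic. By Cauchy's existence theorem, at distance \(\rho\) from \(E\) the projective parametrizations are defined on disks of radius at least a fixed power of \(\rho\). So \(\phi\) is bounded above by a multiple of \(1+|\log\rho|\), and extends to a psh weight on \(K_\F+lE\) for large \(l\). By (\ref{eq:bounded}), it is less singular than \(\frac1k\log|s|\). For psh weights that are locally bounded outside a divisor, the Monge--Amp\`ere mass of the complement is finite, and does not decrease when the weight becomes less singular \cite[Prop.~1.6 and Thm.~1.16]{BEGZ10}. Since \([s]\) is birational, \(0<\mu(Y)<\infty\).

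On the frames of a tube, \(\mu=p_t(\gamma\ii)\,d\gamma\,d\kappa(t)\), where \(d\gamma\) is the Haar measure and \(p_t\) is given by Lemma~\ref{lem:poly}. Thus \(g\in G\) has Jacobian \(p_t(\gamma g\ii)/p_t(\gamma\ii)\), and the integral of this Jacobian is at most \(\mu(Y)\). Let \(\mathcal M_Rp_t(z)\) be the mean of \(p_t\) on the hyperbolic circle of center \(z\) and radius \(R\). Averaging in \(g\), we get
\[\int_Y\frac{\mathcal M_Rp}{p}\,d\mu\leq\mu(Y).\]
By Fatou's lemma, for almost every \((t,z)\) the means are bounded along a sequence \(R_j\to\infty\). On each circle centered at \(z\), the function \(p_t\) is a non-negative trigonometric polynomial of degree at most \(d\), and is therefore at most \(2d+1\) times its mean. On each geodesic through \(z\) it is a Laurent polynomial in \(e^R\), bounded at the points \(\pm R_j\). Hence \(p_t\) is constant.
\end{proof}

\subsection{Strict points} We say that a psh function \(\phi\) is \emph{strict} at a point if, near it, \(\phi\geq\psi+\varrho\) with equality at the point, where \(\psi\) is psh and \(\varrho\) is smooth and strictly psh. This property passes to restrictions to submanifolds. In coordinates centered at the point we may take \(\varrho=\eta|x|^2\). Then, for every small holomorphic disk \(\alpha\) centered there,
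\begin{equation}\label{eq:strict}
\frac1{2\pi}\int_0^{2\pi}\phi(\alpha(e^{\ii\theta}))\,d\theta-\phi(\alpha(0))\geq\eta\,|\alpha'(0)|^2.
\end{equation}
If \(\phi\) is continuous, a strict point lies in the support of its Monge--Amp\`ere measure. Otherwise \(\phi\) would be maximal near the point, and the inequality \(\phi\geq\psi+\eta\rho^2\) would propagate from the sphere of radius \(\rho\) to its center. The converse holds almost everywhere.

\begin{lemma}\label{lem:strict}
A continuous psh function \(\phi\) on an open subset of \(\CC^n\) is strict at \((\ddc\phi)^n\)-almost every point.
\end{lemma}

\begin{proof}
On a relatively compact ball, let \(\psi_j\) be the largest psh minorant of \(\phi-|x|^2/j\), and \(E_j\) the closed set on which the two functions agree. The function \(\phi\) is strict on \(E=\bigcup E_j\). By balayage, \((\ddc\psi_j)^n\) is carried by \(E_j\). If \(u\leq v\) are bounded psh functions, then \((\ddc u)^n\leq(\ddc v)^n\) on \(\{u=v\}\). Taking \(u=\psi_j+|x|^2/j\) and \(v=\phi\), we get \((\ddc\psi_j)^n\leq\mathbf 1_E(\ddc\phi)^n\). Since \(\psi_j\to\phi\) uniformly, the left-hand side tends to \((\ddc\phi)^n\).
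\end{proof}

\subsection{Bounded geodesics} We have no control on the holonomy near \(M\setminus M^\circ\), so we cannot apply Pesin theory to \(\mu\). We will apply it to geodesics that lie in \(\mu\)-typical leaves but stay in a compact set. They are found by an argument from invariant percolation on trees (compare with \cite{Hag97}). Let \(\mathrm{Aff}\subset G\) be the stabilizer of \(\infty\).

\begin{lemma}\label{lem:nu}
There is a sequence of compactly supported probability measures \(\nu\) on \(Y\), invariant under the geodesic flow, such that:
\begin{enumerate}
\item every \(G\)-invariant Borel set of full \(\mu\)-measure has full measure for each \(\nu\);
\item every closed \(\mathrm{Aff}\)-invariant set that has full measure for each \(\nu\) contains \(\supp\mu\).
\end{enumerate}
\end{lemma}

\begin{proof}
Normalize \(\mu\) to have mass one. Fix a Schottky subgroup of \(G\) of rank two, with limit set \(\Lambda\subsetneq\partial\HH\), and let \(\sigma\) run over its two generators and their inverses. For \(L\subset Y\) and \(y\in L\), let \(\deg_L(y)\) be the number of \(\sigma\) with \(y\sigma\in L\). Set \(e(L)=\int_L(\deg_L-2)\,d\mu\).

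Start with a compact set \(L_0\) of measure at least \(1-\delta\), so that \(e(L_0)\geq2-8\delta\). Let \(L_{j+1}\) be obtained from \(L_j\) by removing the points of degree at most one. By the invariance of \(\mu\), this lowers \(\int\deg\,d\mu\) by at most twice the measure removed. Hence \(e(L_j)\) is non-decreasing, and \(L=\bigcap L_j\) satisfies \(2\mu(L)\geq e(L)\geq2-8\delta\). Every point of \(L\) has degree at least two in \(L\).

The non-backtracking random walk on the oriented edges \(\{(y,\sigma)\mid y,y\sigma\in L\}\) preserves the product of \(\mu\) with the counting measure. It gives a finite shift-invariant measure on the pairs formed by a point \(y\) and a bi-infinite reduced word along which \(y\) stays in \(L\). The marginal of \(y\) is equivalent to \(\mu|_L\). A word determines a geodesic of \(\HH\) with endpoints in \(\Lambda\), hence, through \(y\), an orbit of the geodesic flow. The shift corresponds to the passage of this geodesic from one Schottky fundamental domain to the next. By suspension we obtain a flow-invariant probability measure \(\nu\), carried by the product of \(L_0\) with a compact subset of \(G\). Let \(\delta\) run through a sequence tending to zero. Property (1) is clear.

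Let \(Z\) be as in (2). For \(\mu\)-almost every \(y\), the closed set \(\{g(\infty)\mid yg\in Z\}\) meets \(\Lambda\). By the invariance of \(\mu\), it meets all the translates of \(\Lambda\) by a countable dense subset of \(G\). Every interval contains such a translate, so this closed set is the whole circle, and \(y\in Z\).
\end{proof}

\section{Normal forms along unstable manifolds}\label{sec:normal}

\subsection{Chains} Fix one of the measures \(\nu\). For \(y\in\supp\nu\), choose measurably a tube \(U_y\) over the unit ball of \(\CC^d\), with \(D_0=\HH\) and \(\Pi_0=y\). By compactness, we may obtain all of them from finitely many tubes, by bounded affine changes of \(t\) and bounded M\"obius changes of \(z\). The families of disks are then equicontinuous.

Let \(y_j(z)=y(4^{-j}z)\), let \(D^j_t\) be the disks of \(U_{y_j}\), and let \((f_j,g_j)\) be the holonomy from \(U_{y_j}\) to \(U_{y_{j+1}}\). We have \(f_j(0)=0\) and \(g_j(0)z=4z\). By compactness again, these holonomies and their inverses are defined and uniformly bounded over a ball of fixed radius. The theorems of Oseledets and Pesin therefore apply to the sequence \((f_j)\) \cite[Chs.~4 and~7]{Arn98}. The goal of this section is the following result.

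\begin{prop}\label{prop:normal}
For \(\nu\)-almost every \(y\), no Lyapunov exponent vanishes, and the stable and unstable manifolds have the same dimension \(m\). In particular \(d=2m\). The germs of both manifolds are contained in \(\supp\kappa\). Over each of them, \(U_y\) is isomorphic to the germ of the Siegel tube at \(x=0\). On the central fiber the isomorphism is the identity for the unstable manifold, and \(z\mapsto-1/z\) for the stable one.
\end{prop}

Let \(P\) be a ball, or a product of two balls, centered at \(0\). A \emph{chain} over \(P\) on an interval of integers is a sequence of holomorphic maps \(\tau_j:(P,0)\to(\CC^d,0)\), indexed by the interval, with \(\tau_{j+1}=f_j\circ\tau_j\). Its \emph{size} is \(\sum_j\sup|\tau_j|\).

\begin{lemma}\label{lem:pesin}
For \(\nu\)-almost every \(y\) and every \(\delta>0\), the following hold.
\begin{enumerate}
\item If zero is an exponent, then for large \(N\) there are chains over \(\DD\) on \([-N,N]\), of size tending to zero, with \(|\tau_0'(0)|\geq(3/4)^N\).
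\item Otherwise, there are parametrizations \(W^u\) and \(W^s\) of local unstable and stable manifolds by balls \(P^u\) and \(P^s\), a sequence \(N\to\infty\), and chains over \(P^u\times P^s\) on \([-N,0]\), of size at most \(\delta\), such that \(\tau_0\) is injective and, locally uniformly,
\[\tau_0(x,w)\to W^u(x),\qquad\tau_{-N}(x,w)\to W^s(w),\qquad D_t^{-N}\to D^0_t.\]
\end{enumerate}
\end{lemma}

\begin{proof}
This is the Lyapunov--Perron construction on a finite interval. In Lyapunov norms of tolerance \(\eta\), the non-linear part of \(f_j\) has Lipschitz constant at most \(l_j\rho\) on the ball of radius \(\rho\leq1/l_j\), where \(l_{j\pm1}\leq e^\eta l_j\). Prescribe the unstable component of an orbit at the last time, its stable component at the first time and, in case (1), its central component at time \(0\). By variation of constants, the orbit is the fixed point of a contraction for a weighted supremum norm, and it depends holomorphically on the prescribed data. Let \(\lambda\) be small with respect to \(1\) and to the non-zero exponents, and \(\eta\ll\lambda\).

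In case (1), use the weight \(e^{\lambda|j|}\). Prescribe zero stable and unstable components, and the central component \(pe^{-2\lambda N}v\), with \(p\in\DD\) and \(v\) a unit central vector.

In case (2), use the weight \(e^{\lambda j}+e^{-\lambda(N+j)}\), and prescribe small components \(x\) and \(w\). By Poincar\'e recurrence, choose the integers \(N\) so that the measurable data at \(y_{-N}\) (tube, sequence of holonomies, Lyapunov frame and constant \(l\)) converge to those at \(y\). The radii of \(P^u\) and \(P^s\) can then be taken independent of \(N\). Every limit of \(\tau_0(x,w)\) has unstable component \(x\) and a small, exponentially decreasing backward orbit, so it equals \(W^u(x)\). The same argument applies to \(\tau_{-N}\). Finally, \(\tau_0\) determines the orbit, hence \((x,w)\).
\end{proof}

Over a long chain, the disks are exponentially close to being constant.

\begin{lemma}\label{lem:flat}
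Consider a chain over \(P\) on \([i,i+N]\), with small enough size \(\delta\) and large enough \(N\), and let \(\epsilon=2^{-N}\). On \(\frac12P\) there are holomorphic maps \(\gamma_j\) to \(\mathrm{PSL}(2,\CC)\) and real functions \(A,B,C\), all bounded independently of the chain, such that
\begin{equation}\label{eq:gauge}\gamma_j(p)^{-1}D^j_{\tau_j(p)}=4^{j-i}\epsilon\,\Delta_p,\end{equation}
where
\[\Delta_p=\bigl\{\Im z>\epsilon\bigl(A(p)+B(p)\Re z+C(p)|z|^2\bigr)\bigr\}.\]
Moreover, \(\gamma_j(0)\) is the identity, \(\gamma_i(p)\) fixes \(\infty\), and \(\gamma_{i+N}(p)\) fixes \(0\).
\end{lemma}

\begin{proof}
Using the maps \(g_j(\tau_j(p))\), pull back the point \(0\) from the last time and push forward the point \(\infty\) from the first. These maps differ from \(z\mapsto4z\) by \(O(|\tau_j|)\), so both operations are contractions up to this error. We obtain two holomorphic sections at each time, and the sum over \(j\) of their distances to \(0\) and \(\infty\) is \(O(\delta)\). After sending them to \(0\) and \(\infty\), the map \(g_j\) becomes \(z\mapsto4e^{\eta_j(p)}z\), with \(\sum|\eta_j|=O(\delta)\). The factors \(e^{\eta_j}\) can be absorbed by homotheties. This gives maps \(\gamma_j=\mathrm{id}+O(\delta)\), normalized as stated, and a tube \(\Delta\) over \(P\) satisfying (\ref{eq:gauge}).

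A disk close to \(\HH\) has the form \(\{\Im(e^{-\ii\vartheta}z)>a+a'|z|^2\}\), with \((\vartheta,a,a')\) small. Multiplication by \(\lambda>0\) changes this triple into \((\vartheta,\lambda a,a'/\lambda)\). Both \(\epsilon\Delta_p\) and \(\epsilon^{-1}\Delta_p\) are close to \(\HH\). So the triple of \(\Delta_p\) satisfies \(|\vartheta|\leq1/10\) and \(|a|,|a'|\leq\epsilon\). It remains to show that \(\vartheta\) is pluriharmonic up to \(O(\epsilon)\).

Let \(Q=\{e^{\rho+\ii\theta}\mid|\rho|\leq1,\ |\theta|\leq1/2\}\). In it, the complement of \(\Delta_p\) is given by \(\theta\leq\vartheta(p)+\theta_p(\rho)\), with \(|\theta_p|\leq4\epsilon\). Consider on this complement the harmonic function
\[\chi=\theta-12\epsilon(\rho^2-\theta^2).\]
Its maximum is at least \(\vartheta-4\epsilon\), while on \(\partial Q\) it is at most \(\vartheta-5\epsilon\). By (M), the maximum is a psh function \(\psi_+=\vartheta+O(\epsilon)\). In the same way, \(-Q\) gives a psh function \(\psi_-=-\vartheta+O(\epsilon)\).

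Let \(\tilde\psi_\pm\) be their convolutions with a fixed radial kernel. Then
\[0\leq\tilde\psi_+-\psi_+\leq(\tilde\psi_++\tilde\psi_-)-(\psi_++\psi_-)=O(\epsilon).\]
The current \(\ddc\psi_+\leq\ddc(\psi_++\psi_-)\) has local mass \(O(\epsilon)\). So \(\ddc\tilde\psi_+\) is \(O(\epsilon)\) together with its derivatives, and has a potential of size \(O(\epsilon)\) on \(\frac23P\). Thus \(\vartheta=\Re\zeta+O(\epsilon)\), with \(\zeta\) holomorphic, zero at \(0\), and uniformly bounded on \(\frac12P\). Composing every \(\gamma_j\) with \(z\mapsto e^{\ii\zeta(p)}z\) finishes the proof.
\end{proof}

The potential of the tube \(\Delta\) satisfies, locally uniformly for \(z\in\HH\),
\begin{equation}\label{eq:expansion}
\phi_\Delta=-\log(2\Im z)+\epsilon\,u_z(p)+O(\epsilon^2),\qquad u_z=\frac{A+B\,\Re z+C|z|^2}{\Im z}.
\end{equation}

\subsection{Proof of Proposition~\ref{prop:normal}} By Lemmas~\ref{lem:strict} and~\ref{lem:nu}, for \(\nu\)-almost every \(y\) the potential of \(U_y\) is strict at some point \((0,z_0)\). Fix such a \(y\) for which Lemma~\ref{lem:pesin} holds.

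\smallskip\noindent\emph{Step 1: there is no zero exponent.} Otherwise, apply Lemma~\ref{lem:flat} to the chains of Lemma~\ref{lem:pesin}(1). Here \(\epsilon=4^{-N}\), and the factor in (\ref{eq:gauge}) is \(1\) at time \(0\). By (\ref{eq:expansion}), \(\phi\) is harmonic up to \(O(4^{-N})\) along the disk \(p\mapsto(\tau_0(p),\gamma_0(p)z_0)\). Restricting \(p\) to a small fixed disk, (\ref{eq:strict}) gives \((9/16)^N\lesssim4^{-N}\), which is absurd.

\smallskip\noindent\emph{Step 2: passing to the limit.} Apply Lemma~\ref{lem:flat} to the chains of Lemma~\ref{lem:pesin}(2). After shrinking \(P=P^u\times P^s\) and taking a subsequence, \(\gamma_0\) and \(\gamma_{-N}\) converge uniformly. By (\ref{eq:gauge}), so do the disks \(\epsilon^{-1}\Delta_p\) and \(\epsilon\Delta_p\), and thus the functions \(A\) and \(C\). We keep the same letters for the limits, which satisfy
\begin{equation}\label{eq:ends}
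\gamma_0^{-1}D^0_{W^u(x)}=\{\Im z>A\},\qquad\gamma_{-\infty}^{-1}D^0_{W^s(w)}=\{\Im(-1/z)>C\},
\end{equation}
where \(\gamma_{-\infty}=\lim\gamma_{-N}\).

For fixed \(x\), the map \(\gamma_0(x,0)^{-1}\gamma_0(x,w)\) is holomorphic in \(w\), fixes \(0\), and sends \(\{\Im z>A(x,w)\}\) onto \(\{\Im z>A(x,0)\}\). The image of \(\infty\) lies on a fixed circle, so it is constant. The map is thus a homothety whose ratio is positive and holomorphic in \(w\), and hence it is the identity. Therefore \emph{\(A\) depends only on \(x\)}. Likewise, \emph{\(C\) depends only on \(w\)}.

By (\ref{eq:expansion}), the functions \(u_{\ii\pm1}=A+2C\pm B\) of the sequence are psh up to errors \(O(\epsilon)\). Along a subsequence they converge in \(L^1\) to psh functions. The sum of these two limits is continuous, so each of them is. Hartogs' lemma bounds each sequence from above by its limit plus \(o(1)\), and the sum converges uniformly. Hence \(B\) converges locally uniformly too, and the limit \(u_z\) is psh for every \(z\in\HH\).

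Fix \(z\in\HH\), and use the coordinate \(\zeta\) given by \(z+\sqrt\epsilon\,\zeta\) on the fibers of \(\Delta\). After subtracting harmonic polynomials in \(\zeta\), the functions \(\epsilon^{-1}\phi_\Delta\) converge locally uniformly to \(|\zeta|^2/(2\Im z)^2+u_z(p)\). So their Monge--Amp\`ere measures converge. The map \(\tau_0\) is a biholomorphism onto its image, so (\ref{eq:MA}) holds for \(\Delta\). We obtain
\begin{equation}\label{eq:limitMA}(\ddc u_z)^d=\kappa_\infty\qquad\text{for all }z\in\HH,\end{equation}
where \(\kappa_\infty\) is a constant multiple of \(\lim\epsilon^{-d}\tau_0^*\kappa\) and does not depend on \(z\).

\smallskip\noindent\emph{Step 3: the dimensions.} Write \(u_z=\alpha A+\beta B+\alpha'C\), where \((\alpha,\beta,\alpha')\) runs over the sheet \(\alpha\alpha'-\beta^2=1\), \(\alpha>0\). Let \(d_u\) and \(d_s\) be the unstable and stable dimensions. For \(\beta=0\), equation (\ref{eq:limitMA}) reads
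\[\kappa_\infty=\binom d{d_u}\alpha^{d_u-d_s}(\ddc A)^{d_u}\otimes(\ddc C)^{d_s}.\]
By (\ref{eq:ends}), the potential of \(U_y\) over the unstable manifold is, up to a pluriharmonic function, \(-\log(\Im z-A)\). Its Monge--Amp\`ere measure is a positive function times \((\ddc A)^{d_u}\wedge\ii\,dz\wedge d\bar z\). This measure is not zero, since the potential is strict at \((0,z_0)\). So \((\ddc A)^{d_u}\neq0\), and likewise \((\ddc C)^{d_s}\neq0\). Hence \(\kappa_\infty\neq0\) and \(d_u=d_s=m\). By homogeneity, on the cone \(\alpha,\alpha'\geq0\), \(\alpha\alpha'\geq\beta^2\), the function \(\alpha A+\beta B+\alpha'C\) is psh and
\begin{equation}\label{eq:identity}\bigl(\ddc(\alpha A+\beta B+\alpha'C)\bigr)^{2m}=(\alpha\alpha'-\beta^2)^m\kappa_\infty.\end{equation}

\smallskip\noindent\emph{Step 4: solving the equation.} For fixed \(w\), the functions \(\alpha A\pm B\) are psh in \(x\) for every \(\alpha>0\). So \(B\) is pluriharmonic in \(x\), and likewise in \(w\). Thus \(B\) is smooth, and \(\ddc B\) is determined by the matrix \(b=(\partial^2B/\partial x_i\partial\bar w_j)\), which is holomorphic in \(x\). Normalize the volume \(dV\) so that Monge--Amp\`ere measures are determinants times \(dV\). The coefficient of \(\beta^{2m}\) in (\ref{eq:identity}) gives
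\[\kappa_\infty=|\det b|^2dV.\]
In particular, \(\det b\not\equiv0\) and \(\kappa_\infty\) has full support. Since \(\tau_0(x,w)\to W^u(x)\), the unstable manifold lies in \(\supp\kappa\).

Let \(\mathbf H\) and \(\mathbf H'\) be the complex Hessians of \(A\) and \(C\). They are positive matrices of measures. Let \(H(x)\) and \(H'(w)\) be the densities of their absolutely continuous parts. Since \(A+B+C\) is psh,
\[\begin{pmatrix}H&b\\b^*&H'\end{pmatrix}\geq0\]
almost everywhere. As \(b\) is invertible almost everywhere, we get \(H'>0\) and \(H\geq bH'^{-1}b^*\). On the other hand, the coefficient of \(\alpha\alpha'\beta^{2m-2}\) in (\ref{eq:identity}) gives, where \(\det b\neq0\),
\[\operatorname{tr}\bigl(b^{-1}\mathbf H\,b^{*-1}\mathbf H'\bigr)=m\,dV.\]
The absolutely continuous parts already contribute at least \(m\,dV\) to the left-hand side, and the other parts contribute non-negative measures. Therefore \(H=bH'^{-1}b^*\) almost everywhere, and the singular part of \(\mathbf H\) is carried by a proper analytic subset. This singular part vanishes because \(A\) is bounded.

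Fix a typical \(w\). The functions \(\partial B/\partial\bar w_j(\cdot,w)\) are pluriharmonic, so the columns of \(b(\cdot,w)\) are differentials of holomorphic functions. The equality \(\mathbf H=bH'(w)^{-1}b^*\) now says that
\[A=|F|^2+\Im F_0,\]
with \(F:P^u\to\CC^m\) and \(F_0:P^u\to\CC\) holomorphic and vanishing at \(0\). The potential \(-\log(\Im z-A)\) is smooth, and strict at \((0,z_0)\), so \(dF(0)\) is invertible. The map \((x,z)\mapsto(F(x),z-F_0(x))\) is the required isomorphism with the Siegel tube. The statements on the stable manifold follow by reversing time.\qed

\section{Local homogeneity}\label{sec:local}

\subsection{Siegel families} Let \(\mathcal Y\) be the closure of \(\supp\mu\) in \(\mathcal O(\HH)^{r+1}\). It is compact by (\ref{eq:bounded}). A \emph{Siegel family} of radius \(\rho\in(0,\infty]\) is a holomorphic map \(\Sigma:\mathbb S\cap\{|x|<\rho\}\to\CC^{r+1}\) such that \(z\mapsto\Sigma(x,z+\ii|x|^2)\) belongs to \(\mathcal Y\) for every \(x\). Its \emph{base} is \(\Sigma(0,\cdot)\). These families have three elementary properties.

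\begin{itemize}
\item Those of a given radius form a compact set, by Montel's theorem.
\item The map \(z\mapsto az+b\) of \(\mathrm{Aff}\) acts by \(\Sigma\mapsto a^k\Sigma(\sqrt a\,x,az+b)\). This divides the radius by \(\sqrt a\) and induces the usual action on bases.
\item Suppose that the base is given by a frame of a tube \(U\). Near \(x=0\), \(\Sigma\,dz^k\) is the pull-back of \(S\,dz^k\) by a morphism \(\mathbb S\to U\), whose base map \(W\) takes values in \(\supp\kappa\). The domain of this morphism is locally uniform in \(\Sigma\), and the morphism depends continuously on \(\Sigma\).
\end{itemize}

For the last property, note that \(Y\), being locally compact, is open in its closure. So \(\Sigma\) can be read in the frames of \(U\). The resulting map is holomorphic because, near a point sent to \(M^\circ\), it is the expression of \([\Sigma]\) in a flow box. We call the image of \(W\) a \emph{plaque}.

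\begin{prop}\label{prop:siegel}
Every point of \(\supp\mu\) is the base of a Siegel family of infinite radius.
\end{prop}

\begin{proof}
Let \(\rho(y)\) be the supremum of the radii of the families based at \(y\), or zero if there are none. By compactness, \(\rho\) is upper semicontinuous, and the supremum is attained when positive. We have \(\rho(y_1)=2\rho(y)\), and \(\rho>0\) \(\nu\)-almost everywhere by Proposition~\ref{prop:normal}. Since \(\nu\) is invariant, \(\rho=\infty\) \(\nu\)-almost everywhere. The set \(\{\rho=\infty\}\) is closed and \(\mathrm{Aff}\)-invariant, and Lemma~\ref{lem:nu} applies.
\end{proof}

From now on, all Siegel families have infinite radius.

\begin{prop}\label{prop:smooth}
There is a tube of \(\F\), over a ball \(T\), such that \(\supp\kappa=T\), the form \(h\) is of class \(C^{10}\), and the following holds at each \(t\in T\). For suitable identifications \(D_t=\HH\) and \(T_tT=\CC^m\times\CC^m\),
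\begin{equation}\label{eq:standard}
c(z)(x,w)=\frac{|x|^2+2\,\Re z\,\Re\langle x,w\rangle+|z|^2|w|^2}{\Im z}.
\end{equation}
\end{prop}

\begin{proof}
Take \(y\) as in Proposition~\ref{prop:normal}, with Oseledets splitting \(E^u\oplus E^s\), and work in \(U_y\). Let \(\Sigma\) be any Siegel family based at \(y\). The families \(4^{jk}\Sigma(2^jx,4^jz)\) are based at the points \(y_{-j}\), which stay in a compact subset of \(Y\). Their base maps are therefore bounded on a fixed ball. So the \(j\)-th backward iterate of \(W(x)\) is \(O(2^{-j}|x|)\), and \(W\) maps into the unstable manifold. Over this manifold the tube is a Siegel tube, and morphisms preserve \(c\). Hence \(dW(0)\) is an isomorphism onto \(E^u\). In the same way, the plaques of the families based at \(y(-1/z)\) are tangent to \(E^s\).

By Proposition~\ref{prop:siegel} and compactness, two plaques pass through every point of \(\supp\kappa\) close to \(0\). They are holomorphic graphs of fixed size over \(E^u\) and over \(E^s\), and their slopes are as small as we wish if we shrink the neighborhood and the plaques. Along them, \(h\) is obtained from \(2(\Im z-|x|^2)\) by a bounded holomorphic change of gauge. So its derivatives of any given order along the plaques are uniformly bounded.

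Suppose that a point \(t\) close to \(0\) is not in \(\supp\kappa\), and let \(t'\) be a nearest point of \(\supp\kappa\). Both plaques through \(t'\) lie in \(\supp\kappa\), so both are tangent to a sphere centered at \(t\). This is impossible, since they are transverse. Hence \(\supp\kappa\) contains a neighborhood of \(0\). By Lemma~\ref{lem:journe}, \(h\) is of class \(C^{10}\) on a smaller one, \(T\).

At \(t\in T\), the points at infinity of the two Siegel families are distinct points of \(\partial D_t\). Send them to \(\infty\) and \(0\), and write \(c\) as in (\ref{eq:c}). On the tangent space of the first plaque, \(c_+\) is positive definite and \(c_0=c_-=0\). On that of the second, \(c_-\) is positive definite and \(c_0=c_+=0\). Since \(c_\pm\geq0\), in suitable coordinates we have \(c_+=|x|^2\), \(c_-=|w|^2\) and \(c_0=2\Re\langle bx,w\rangle\) for some matrix \(b\). By (\ref{eq:MA}),
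\[\det c(z)=\det\bigl(1+(\Re z/\Im z)^2(1-b^*b)\bigr)\]
does not depend on \(z\). So \(b\) is unitary, and we may take it to be the identity.
\end{proof}

\subsection{The transverse geometry} Write \(\CC^m\times\CC^m=\RR^2\otimes\CC^m\). The form (\ref{eq:standard}) is the tensor product of the Hermitian norm of \(\CC^m\) with the unimodular quadratic form on \(\RR^2\) that corresponds to \(z\in\HH\). The identifications in Proposition~\ref{prop:smooth}, which we call \emph{adapted frames}, thus form a principal bundle over \(T\) with group
\[(\mathrm{SL}(2,\RR)\times\mathrm U(m))/\{\pm1\}.\]
This group preserves the non-degenerate symmetric form \(\det\otimes\,\Im\langle\cdot,\cdot\rangle\), which defines a pseudo-Riemannian metric on \(T\), invariant under the complex structure \(J\). Let \(\nabla\) be its Levi-Civita connection and \(\mathrm{Rm}\) its curvature. The subalgebra \(\mathfrak{sl}(2,\RR)\otimes1\) defines a subbundle \(\mathfrak q\subset\mathrm{End}(TT)\). It is the adjoint bundle of the \(G\)-bundle of frames, and so it carries the Chern connection \(\nabla'\). Isomorphisms of tubes preserve all of these objects.

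\begin{prop}\label{prop:model}
The tube of Proposition~\ref{prop:smooth} is locally isomorphic to the model tube. Every germ of automorphism of the model tube is induced by an element of \(\mathrm{PU}(m+1,1)\).
\end{prop}

\begin{proof}
Consider the tensors \(\nabla J\), \(\nabla\mathrm{Rm}\) and \(\nabla|_{\mathfrak q}-\nabla'\), as continuous equivariant functions on the adapted frames. They take values in representations in which \(-1\in\mathrm{SL}(2,\RR)\) acts by \(-1\), so that the diagonal subgroup has no zero weight. By Poincar\'e recurrence for \(\mu\), the geodesic of almost every frame is brought back near this frame by holonomies, at arbitrarily large positive and negative times. The value of each tensor at the frame thus stays bounded under sequences of diagonal matrices going to infinity in both directions. It is therefore zero. So \(T\) is pseudo-K\"ahler and locally symmetric, \(\mathfrak q\) is parallel, and \(\nabla\) induces \(\nabla'\).

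It follows that \(\mathrm{Rm}\) takes values in \(\mathfrak{sl}(2,\RR)\oplus\mathfrak u(m)\). Its first component is the curvature of \(\nabla'\), which is prescribed by (\ref{eq:standard}).

Everything proved so far applies to the foliation of a compact quotient of \(\BB^{m+1}\) (Section~\ref{sec:model}), hence, by homogeneity, to the whole model tube. Identify tangent spaces of \(T\) and \(\mathcal L\) through adapted frames, and let \(K\) be the difference of the two curvature tensors. It is a K\"ahler curvature tensor with values in \(1\otimes\mathfrak u(m)\). On vectors of type \((1,0)\), the Bianchi identity reads \(K(u,\bar w)v=K(v,\bar w)u\). If \(u\in e_1\otimes\CC^m\) and \(v\in e_2\otimes\CC^m\), the two sides lie in complementary subspaces, so both vanish. Hence \(K=0\).

By Cartan's theorem on locally symmetric spaces \cite[Ch.~8]{ON83}, the identification extends to a local isometry. This isometry preserves the parallel objects \(J\) and \(\mathfrak q\). The disk \(D_t\) is a sheet of a hyperboloid in \(\mathfrak q_t\), so the isometry lifts to the tubes, by a map that is M\"obius on fibers and preserves the connections. Since horizontal spaces are complex, the lift is holomorphic.

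A germ of automorphism of the model tube is an isometry of the base, and is determined by the image of one adapted frame. In particular, \(\mathrm{PU}(m+1,1)\) acts freely on the adapted frames of \(\mathcal L\). These form a connected manifold of dimension \(4m+3+m^2\), which is the dimension of the group. So the action is transitive, and the second statement follows.
\end{proof}

\section{Global consequences}\label{sec:global}

Theorem~\ref{thm:circular} is proved in this section. By Proposition~\ref{prop:model}, we may regard \(T\) as a connected open subset of \(\mathcal L\), and its tube as an open subset of \(\X\). The form \(S\,dz^k\) becomes a holomorphic map \(S(p,\zeta)\), homogeneous of degree \(k\) in \(\zeta\in T_p\BB=\CC^{m+1}\), defined when the line \(p+\CC\zeta\) belongs to \(T\).

\begin{prop}\label{prop:extend}
The map \(S\) extends to a holomorphic symmetric differential of degree \(k\) on \(\BB\), with values in \(\CC^{r+1}\).
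\end{prop}

\begin{proof}
Let \(\ell\in T\) and \(\xi\in\ell\cap\partial\BB\). Take a Siegel family based at a frame of \(\ell\) that sends \(\infty\) to \(\xi\). Under the corresponding morphism, the points at infinity of the fibers of \(\mathbb S\) give a holomorphic map to \(\partial\BB\), which must be constant. So the morphism takes values in the Siegel tube of the lines through \(\xi\). It has the form \((x,z)\mapsto(F(x),a(x)z+b(x))\), and we may normalize it to be the identity on the central fiber. Then \(a\) is positive, hence equal to \(1\), and \(|F|^2=|x|^2+\Im b\). This forces \(b=0\) and \(F\) unitary. The Siegel family thus provides the following extension, where \(\|\cdot\|_p\) is the complex hyperbolic norm.
\begin{itemize}
\item[(E)] The map \(p\mapsto S(p,\xi-p)\) extends from a neighborhood of \(\ell\cap\BB\) to \(\BB\), and satisfies \(|S(p,\xi-p)|\lesssim\|\xi-p\|_p^k\), with a constant independent of \(\ell\) and \(\xi\).
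\end{itemize}

We next show that \(S\) is polynomial in \(\zeta\). Move a given point of the tube, by an automorphism of \(\BB\subset\CC\times\CC^m\), to \(p=0\), \(\ell=\CC\times\{0\}\). Expand
\[S\bigl((z,0),(1,w)\bigr)=\sum_jS_j(z,w),\]
with \(S_j\) holomorphic in \(z\in\DD\) and homogeneous of degree \(j\) in \(w\). Apply (E) to \(\xi=(-\bar\lambda,0)\), with \(|\lambda|=1\). It shows that \(w\mapsto S((0,w),(1,\lambda w))\) is uniformly bounded on \(|w|\leq1/2\). The homogeneous part of degree \(j\) of this map is a polynomial in \(\lambda\), in which the coefficient of \(\lambda^j\) is \(S_j(0,w)\). By Cauchy's estimates, \(|S_j(0,w)|\lesssim2^j|w|^j\).

The same estimate holds after moving \((z,0)\) to the origin. The transvection from the origin to \((z,0)\) has differential \(\mathrm{diag}(1-|z|^2,\sqrt{1-|z|^2}\,\mathrm{Id})\). Hence
\[|S_j(z,w)|\lesssim2^j|w|^j(1-|z|^2)^{j/2-k}.\]
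By the maximum principle, \(S_j=0\) for \(j>2k\). So the germ of \(S(p,\cdot)\) is rational, with poles only on the hyperplane orthogonal to \(\ell\). The same is true for the nearby lines through \(p\), so there are no poles: \(S(p,\cdot)\) is a homogeneous polynomial of degree \(k\).

Fix \((p_0,\ell_0)\) in the tube and \(\xi_0\in\ell_0\cap\partial\BB\). An open piece of the sphere is Zariski dense in \(\CC^{m+1}\). So there are points \(\xi_a\in\partial\BB\) near \(\xi_0\), and polynomials \(L_a\), such that \(Q=\sum_aQ(\xi_a)L_a\) for every polynomial \(Q\) of degree at most \(k\). For \(p\) near \(p_0\),
\[S(p,\zeta)=\sum_aL_a(p+\zeta)\,S(p,\xi_a-p).\]
By (E), the right-hand side extends to \(\BB\times\CC^{m+1}\).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:circular}]
We know that \(n=2m+1\), and Proposition~\ref{prop:extend} extends \(\Pi=[S]\) to a meromorphic map on \(\X\). Let \(\X^\circ\) be the set on which \(S\neq0\) and \(\Pi\) is a local biholomorphism into \(M^\circ\). Its complement is a proper analytic subset. By analytic continuation, on \(\X^\circ\) the map \(\Pi\) preserves the foliations and the projective structures, and \(\Pi^*s=S\). Let
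\[\Gamma=\{\gamma\in\mathrm{PU}(m+1,1)\mid\gamma^*S=S\}.\]
This group is discrete, since it preserves \(\Pi\). By Proposition~\ref{prop:model}, it contains every holonomy between points of \(T\).

By Poincar\'e recurrence, the endpoint of the geodesic of almost every frame over \(T\) is a limit point of \(\Gamma\). So the limit set has non-empty interior in \(\partial\BB\), and is therefore the whole sphere. The group \(\Gamma\) then acts topologically transitively on the pairs of distinct points of \(\partial\BB\) \cite{Ebe72}, and \(\Gamma T\) is dense in \(\mathcal L\). The map \(\Pi\) is an isometry along the leaves over \(\Gamma T\). By continuity, this holds on all of \(\X^\circ\).

Suppose that two points of \(\X^\circ\) have the same image. The germ of \(\Pi^{-1}\circ\Pi\) between them is projective and isometric along the leaves. So it is a germ of automorphism of the model tube, and it preserves \(S\). By Proposition~\ref{prop:model}, it belongs to \(\Gamma\). Thus \(\Pi\) embeds \(\Gamma\backslash\X^\circ\) in \(M^\circ\), taking an invariant volume form of \(\X\) to \(\Omega^n\). The latter has finite mass, and the stabilizers of points of \(\X\) are compact. Hence \(\Gamma\) is a lattice.

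For a suitable normal subgroup \(\Gamma'\subset\Gamma\) of finite index, \(\Gamma'\backslash\BB\) is the complement of a smooth divisor, possibly empty, in a projective manifold \cite{Mok12}. The differential \(S\) is bounded for the complex hyperbolic metric. By the Schwarz lemma this metric is dominated by the Poincar\'e metric of punctured polydisks, so \(S\) has at most poles along the divisor. Thus \(\Pi\) induces a rational map on \(\Gamma\backslash\X\). It is injective on a dense open set, and therefore birational.
\end{proof}

With Proposition~\ref{prop:nondeg}, this also proves Theorem~\ref{thm:main}.

\section{Foliations on surfaces and threefolds}

\begin{proof}[Proof of Theorem~\ref{thm:three}]
By Theorem~\ref{thm:main}, we may suppose that \(K_\F\) is not big. Let \(M^\circ\) be the regular set. The disks still form tubes. Indeed, in the proof of Lemma~\ref{lem:tube}, the equicontinuity given by Proposition~\ref{prop:nondeg} replaces (\ref{eq:bounded}), and \(U\) is pseudoconvex by Levi's theorem on domains of meromorphy. The psh weight \(\phi\) extends across the finitely many singular points. A line bundle carrying a psh weight of positive non-pluripolar mass is big \cite[Section~1]{BEGZ10}. Hence \(\Omega^n=0\) on \(M^\circ\).

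We claim that \(\Omega^2=0\) also when \(n=3\). For a smooth family of disks, let \(\theta\) be the projection onto the vertical tangent bundle, so that \(\omega=\ii\,\theta\wedge\bar\theta\) for the norm \(|dz|/h\). This bundle has curvature form \(-2\Omega\). The covariant differential \(\Psi\) of \(\theta\) is the curvature of the connection, a horizontal \((1,1)\)-form with values in the vertical bundle. Differentiating twice, we get
\begin{equation}\label{eq:bottchern}
\ddc\omega=-2\,\Omega\wedge\omega-\Psi\wedge\bar\Psi=-\Omega^2+(c^2-\Psi\wedge\bar\Psi).
\end{equation}
The last term is quadratic in \(c_+\), \(c_0\) and \(c_-\). By polarization, it is a linear combination of the coefficients of the polynomial \((h(z)c(z))^2\), with weights depending smoothly on \(h\) and \(z\).

Apply this to the approximations \(h^{(j)}\) in the proof of Lemma~\ref{lem:poly}. Since \(\Omega^3=0\), these coefficients tend weakly to zero, with locally bounded mass. The form \(\omega\) is quadratic in \(dh\), and \(dh^{(j)}\to dh\) in \(L^2_{\mathrm{loc}}\), because bounded psh functions have square-integrable gradients. So \(\omega\) is a well-defined, locally integrable form on \(M^\circ\), and (\ref{eq:bottchern}) gives \(\Omega^2=-\ddc\omega\). By flattening the local potentials of a K\"ahler form, we obtain closed semipositive forms \(\beta\) that vanish near the singular points and are positive outside arbitrarily small neighborhoods of them. They satisfy \(\int\Omega^2\wedge\beta=0\), which proves the claim.

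For a smooth family and a form \(\beta\) of bidegree \((d-1,d-1)\) on the base, we have \(\Omega^2\wedge\beta=2\,\omega\wedge c\wedge\beta\). Since \(\Omega^2=0\), the curvatures of the \(h^{(j)}\) tend weakly to zero, and \(\bar\partial(h^{-1}\partial h)=0\). Thus \(h^{-1}\partial h\) is a flat holomorphic connection, and in a suitable holomorphic gauge all the disks are equal to \(\HH\).

Two such gauges differ by a constant element of \(G\). The level sets of \(z\) then define a holomorphic foliation of \(M^\circ\) transverse to \(\F\), hence a holomorphic left inverse of \(T_\F\to TM\). By Hartogs' theorem this inverse extends to \(M\), so \(\F\) is regular. The coordinates \(z\) continue to a developing map \(\widetilde M\to\HH\). On each leaf it is a local isometry from a complete surface, hence a biholomorphism. Therefore \(\widetilde M=\HH\times Z\), where \(Z\) is a fiber of this map.
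\end{proof}

\appendix

\section{On functions that are smooth along two families of plaques}\label{app}

The plaques of Section~\ref{sec:local} need not form foliations, so we need a variant of Journ\'e's lemma \cite{Jou88}. Another such variant is in \cite[Section~8]{Wil13}. As in these references, the proof uses polynomial interpolation.

\begin{lemma}\label{lem:journe}
For all positive integers \(a\), \(b\) and \(q\) there is \(\delta>0\) with the following property. Let \(f\) be a bounded function near \(0\in\RR^a\times\RR^b\). Suppose that each point is the center of two graphs of slope at most \(\delta\), over balls of fixed radius in \(\RR^a\) and in \(\RR^b\) respectively. If these graphs, and the restrictions of \(f\) to them, are uniformly bounded in \(C^{q+1}\), then \(f\) is of class \(C^q\) near \(0\).
\end{lemma}

\begin{proof}
Fix a point near \(0\), and let \(Q_\rho\) be the box of radius \(\rho\) around it. Let \(P\) be a polynomial of degree at most \(q\), with coefficients bounded by \(K\), such that \(g=f-P\) is bounded by \(E\) on \(Q_\rho\). Along each graph, \(g\) is within \(\eta=O((1+K)\rho^{q+1})\) of a polynomial of degree at most \(q\).

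Two points of \(Q_{\rho/4}\) at distance \(O(\delta\rho)\) are joined by two arcs of length \(O(\delta\rho)\), one in a graph of each kind. By Markov's inequality for polynomials, the values of \(g\) at these points differ by \(O(\delta E+\eta)\). So, on each horizontal or vertical slice of \(Q_{\rho/8}\), the function \(g\) is within \(O(\delta E+\eta)\) of a polynomial of degree at most \(q\). Interpolating in one group of variables and then in the other, we approximate \(g\) on \(Q_{\rho/8}\), with the same order of error, by a polynomial of degree at most \(q\) in each group. Let \(P'\) be its Taylor polynomial of order \(q\) at the center. For \(\theta<1/8\),
\[\sup_{Q_\rho}|P'|\leq K_0(E+\eta),\qquad\sup_{Q_{\theta\rho}}|g-P'|\leq K_0\bigl((\delta+\theta^{q+1})E+\eta\bigr),\]
where \(K_0\) depends only on \(a\), \(b\) and \(q\).

Choose \(\theta\), and then \(\delta\), so that \(K_0(\delta+\theta^{q+1})\leq\frac12\theta^{q+1/2}\). Start from \(P=0\) at a small radius \(\rho_0\), with \(E=E_0\rho_0^{q+1/2}\) and \(E_0\geq1\). By induction, at the radii \(\rho=\theta^j\rho_0\) we may take \(E=E_0\rho^{q+1/2}\), while \(K\) stays \(O(E_0\rho_0^{1/2})\). These estimates are uniform in the center of the boxes. By Campanato's characterization of H\"older spaces \cite{Cam64}, \(f\) is of class \(C^{q,1/2}\).
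\end{proof}

\end{document}
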